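# Polynomial parametrization of integer and rational points on complete intersections in many variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over any number field $k$, the integer zeros of a nonsingular system of forms are a finite union of polynomial families, provided that the number of variables is large in terms of the degrees. Over $\mathbb Z$ the same holds for inhomogeneous systems that are smooth, including at infinity. For a smooth complete intersection $X$ of large dimension, finitely many parametrizations cover $X(k)$, and the R-equivalence classes correspond bijectively to the choices of a connected component at each real place. This answers, for these varieties, Colliot-Thélène's question on the finiteness of $X(k)/\mathrm R$.

## Introduction

Let $k$ be a number field with ring of integers $\mathcal O$. A *polynomial family* in $\mathcal O^n$ is the image of $\mathcal O^s$ under an $n$-tuple of polynomials over $\mathcal O$, for some $s$. We ask whether the solutions of
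$$f_1(x)=\dots=f_r(x)=0,\qquad f_i\in\mathcal O[x_1,\dots,x_n],\tag{1}$$
are a finite union of such families.

Write $d_i\ge2$ for the degree of $f_i$ and $F_i$ for its leading form, and put $d=\max d_i$ and $e=2d$. A zero of a system is *nonsingular* if the gradients of its members are linearly independent there. We assume throughout that

**(N)** every nonzero zero of $F=(F_1,\dots,F_r)$ over $\bar k$ is nonsingular.

Thus $F$ defines a smooth complete intersection $X\subset\mathbb P^{n-1}$.

The problem goes back to Skolem [Sk], who raised it for $x_1x_2-x_3x_4=1$. That case was solved by Vaserstein [V] over $\mathbb Z$ and by Larsen and Nguyen [LN] over other number rings. Very short cubic equations are still open [G, §2]. For large $n$, the circle method counts the solutions of (1) [B1], [BH], [FM], and Morin's construction makes low degree hypersurfaces unirational over $\bar k$ (see [HMP]). Neither gives a parametrization reaching every solution.

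We obtain one as soon as $n\ge N(d_1,\dots,d_r)$. **The solutions of (1) in $\mathcal O^n$ are a finite union of polynomial families** if $f=F$, and also if (1) is smooth and $k$ is $\mathbb Q$ or totally imaginary (Theorem 1).

There is a related question for rational points. R-equivalence on $X(k)$ is generated by the pairs of points in the image of $\mathbb P^1(k)$ under a $k$-morphism $\mathbb P^1\to X$. Colliot-Thélène [CT, Question 10.12] asked whether $X(k)/\mathrm R$ is finite for every smooth projective rationally connected variety over a number field. The best result we know for complete intersections of large dimension and arbitrary degrees is due to Zhang [Z]: the rational points of some dense open subset meet only finitely many classes.

We treat all rational points and determine the classes. **Finitely many parametrizations cover $X(k)$, and**
$$X(k)/\mathrm R\;\cong\prod_{v\ \mathrm{real}}\pi_0\bigl(X(k_v)\bigr)$$
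(Theorem 2). Our $N$ is independent of $k$, but it is much larger than Zhang's bound.

The proof rests on a fixed tuple of polynomials $P$ such that every tuple with the same leading forms has a zero given by one polynomial formula. Applying this formula to $f\circ g$, for a suitable family of polynomial maps $g$, parametrizes some solutions of (1). A given solution $x$ is among them if the family contains a map with $g(0)=x$ and $f\circ g=P$. We find that map by the circle method, with denominators bounded independently of $x$.

## 1. An explicit parametrization

We write $S_j$ for the space of forms of degree $j$ in the variables under discussion, and $Df$ for the Jacobian matrix of $f$. The zero polynomial has degree $-\infty$. The first proposition is an affine version of Morin's induction on the degree.

**Proposition 1.** *Let $\delta_1,\dots,\delta_r\ge0$. There are $m$ and $P_1,\dots,P_r\in\mathbb Z[t_1,\dots,t_m]$, with $P_i(0)=0$ and $\deg P_i\le\delta_i$, having the following property. Let $H_i$ be the part of degree $\delta_i$ of $P_i$, and let $\mathcal A$ be the affine space of all tuples $p$ with $\deg(p_i-H_i)<\delta_i$. Then there is a polynomial map $\sigma:\mathcal A\to\mathbb A^m$ over $\mathbb Z$ with*
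$$p(\sigma(p))=0\ \text{ for all }p\in\mathcal A,\qquad \sigma(P)=0.$$

*Proof.* If all $\delta_i$ vanish, take $m=0$ and $P=0$. Otherwise let $P'(t),\mathcal A',\sigma'$ be given by induction for the degrees $\max(\delta_i-1,0)$. For each $i$ with $\delta_i>0$ and each monomial $t^\nu$ of degree $\delta_i-1$, introduce a variable $s_{i\nu}$. Put
$$P_i(t,s)=P_i'(t)+\sum_\nu s_{i\nu}t^\nu ,$$
so that $H_i$ is the last sum. For $\delta_i=0$ put $P_i=0$.

Let $p\in\mathcal A$ and $\delta_i>0$. For a fixed value of $s$, the polynomial $p_i(t,s)$ has degree at most $\delta_i-1$ in $t$. Its coefficient at $t^\nu$ is $s_{i\nu}+p_{i\nu}$, where $p_{i\nu}$ is the coefficient of the monomial $t^\nu$ in $p_i$. Hence there is a unique $s(p)$, affine-linear in $p$, with $p(\cdot,s(p))\in\mathcal A'$. Set
$$\sigma(p)=\bigl(\sigma'(p(\cdot,s(p))),\,s(p)\bigr).$$
This is a zero of $p$. Since $s(P)=0$ and $P(\cdot,0)=P'$, we have $\sigma(P)=0$. ∎

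From now on $m,P,H,\mathcal A,\sigma$ are those belonging to $\delta_i=ed_i-1$.

**Definition.** A *free map* on $\mathbb A^b$, over a field containing $k$, is an $n$-tuple $G$ of forms of degree $e$ in $b$ variables such that $F(G)=0$ and
$$S_{e-2}^n\to\bigoplus_iS_{ed_i-2},\qquad h\mapsto DF(G)h,$$
is onto.

The corresponding maps on $S_{e-1}^n$ and $S_e^n$ are then onto as well. The restriction of a free map to a linear subspace is free. A free map vanishes only at the origin, over any extension field, because $DF(0)=0$.

**Proposition 2.** *Let $G$ be a free map on $\mathbb A^M\times\mathbb A^m$ over $k$. Let $A$ range over $M\times m$ matrices, $B$ over $m\times M$ matrices, and $h$ over $n$-tuples of polynomials of degree less than $e$ in $t=(t_1,\dots,t_m)$. There is a polynomial map $\phi_G(A,B,h)$ over $k$ with $f\circ\phi_G=0$ such that $\phi_G(A,B,h)=h(0)$ whenever*
$$f\bigl(h(t)+G(At,0)\bigr)=P(t),\qquad BA=I.\tag{2}$$

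*Proof.* As in Whitehead's lemma, put
$$\alpha(t)=(At,\;t-BAt),\qquad\beta(a,a')=Ba+a'.$$
Then $\beta\circ\alpha$ is the identity for all $A$ and $B$.

Fix a linear right inverse $\rho$ of the map $DF(G):S_{e-1}^n\to\bigoplus_iS_{ed_i-1}$ on $\mathbb A^{M+m}$. Let $h_{e-1}$ be the part of degree $e-1$ of $h$, and put
$$E=H-DF(G\circ\alpha)h_{e-1},\qquad g=G\circ\alpha+h+\rho(E\circ\beta)\circ\alpha .$$
Since $F(G)=0$, the polynomial $f_i\circ g$ has degree at most $ed_i-1$. Its part of that degree is
$$DF_i(G\circ\alpha)\bigl(h_{e-1}+\rho(E\circ\beta)\circ\alpha\bigr)=H_i-E_i+E_i\circ\beta\circ\alpha=H_i .$$
Thus $f\circ g\in\mathcal A$, and we define
$$\phi_G(A,B,h)=g\bigl(\sigma(f\circ g)\bigr).$$
This is polynomial in $A,B,h$, and it is a zero of $f$.

If (2) holds, then $\alpha(t)=(At,0)$, and comparing the parts of degree $ed_i-1$ gives $E=0$. Hence $f\circ g=P$, and $\phi_G(A,B,h)=g(0)=h(0)$. ∎

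We must now construct free maps and solve (2) with $h(0)$ prescribed.

## 2. Rank

Solving (2) uses the principle that polynomials of high rank specialize to any given polynomials of the same degrees in few variables; compare [KZ] and [BDS]. In this section the ground field is an algebraically closed extension of $k$.

**Definition.** The *rank* $\operatorname{rk}Q$ of a polynomial $Q$ is the codimension at the origin of its critical locus $\{DQ=0\}$. It is $\infty$ if the origin is not critical. A *list* is a finite sequence of forms, each with a specified positive degree. Its rank is the least rank of a nontrivial linear combination of members of equal degree. Its *singular locus* is the set where the gradients of all its members are linearly dependent.

If $Q$ is weighted homogeneous with positive weights, every component of its critical locus contains the origin. The rank is then the ordinary codimension of that locus, as in [B1].

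**Proposition 3.**

*(a) If $\psi$ is a polynomial map with $\psi(0)=0$, then $\operatorname{rk}(Q\circ\psi)\le\operatorname{rk}Q$.*

*(b) If $\psi_\tau(0)=0$ for all $\tau$, and $Q\circ\psi_\tau$ is a polynomial of degree at most $d$ in $\tau$, then each of its coefficients has rank at most $(d+1)\operatorname{rk}Q$.*

*(c) The singular locus of a list of $\ell$ forms of rank $\varrho>0$ has codimension at least $\varrho-\ell+1$.*

*(d) Let $(Q_l)$ be a list, and let $Z(t)$ be a tuple of forms of degree $j\ge1$ with indeterminate coefficients. The coefficients of the $Q_l(Z(t))$ form a list whose rank is at least that of $(Q_l)$.*

*(e) The list $F$ has rank at least $n-r$.*

*Proof.* (a) The critical locus of $Q\circ\psi$ contains the inverse image of that of $Q$. Inverse images under morphisms of affine spaces do not increase local codimension.

(b) Intersecting critical loci shows that rank is subadditive. Apply (a) and interpolation at $d+1$ values of $\tau$.

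(c) Consider a nontrivial combination of all the members. If only linear forms occur, it has no critical points. Otherwise the points at infinity of its critical locus are critical for its part of highest degree, so that locus has codimension at least $\varrho$. The combinations are parametrized by $\mathbb P^{\ell-1}$.

(d) A nontrivial combination of degree $i$ has the form $\sum_l\Lambda_l(Q_l(Z))$. Here the $Q_l$ have degree $i$, and the $\Lambda_l$ are linear functionals on $S_{ij}$, not all zero. Powers of linear forms span $S_{ij}$, so $\Lambda_l(\theta^{ij})\ne0$ for some $l$ and some linear form $\theta$. Substitute $Z=\theta^jy$ and use (a).

(e) By (N), the critical locus of a nontrivial combination of the $F_i$ of equal degree meets $\{F=0\}$ only at the origin. Being a cone, it has dimension at most $r$. ∎

The Taylor coefficients of $f$ at a special point can have small rank. A nonlinear substitution removes this difficulty. Let $\Gamma_j:\mathbb A^{jn^2}\to\mathbb A^n$ be the map each of whose coordinates is a sum of $n$ products of $j$ variables, no variable being used twice. It is a submersion outside a closed set of codimension at least $n$.

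**Proposition 4.** *Let $x$ be a nonsingular zero of $f$.*

*(i) For $c\ge d$, the homogeneous parts of degrees $1,\dots,cd_i$ of*
$$f_i\bigl(x+\Gamma_1(u_1)+\dots+\Gamma_c(u_c)\bigr),\qquad 1\le i\le r,$$
*form a list of rank at least $(n-r)/(d+1)$.*

*(ii) If $G$ is a free map on $\mathbb A^M$ and $M\le n-r$, the homogeneous parts of degrees $1,\dots,ed_i-1$ of*
$$f_i\bigl(x+\Gamma_1(u_1)+\dots+\Gamma_{e-1}(u_{e-1})+G(a)\bigr),\qquad 1\le i\le r,$$
*form a list of rank at least $M/(d+1)$.*

*Proof.* Replace $\Gamma_j(u_j)$ by a vector $z_j$ of indeterminates of weight $j$, and give $a$ weight 1. A nontrivial combination of degree $J$, with coefficients $\gamma_i$, becomes a weighted homogeneous polynomial $Q$ of weight $J$. By the submersion property, the original combination has rank at least $\min(n,\operatorname{rk}Q)$. So it suffices to bound $\operatorname{rk}Q$. Let $\delta$ be the largest $d_i$ with $\gamma_i\ne0$, and put $F^*=\sum_{d_i=\delta}\gamma_iF_i$.

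(i) If $J\le c$, then $Q$ has the nonzero linear term $\sum\gamma_iDf_i(x)z_J$, and its rank is infinite. Otherwise $\delta\le J\le c\delta$. Put $z_j=\tau z$ for all $j$. The coefficient of $\tau^\delta$ is $F^*(z)$ times the number of ways to write $J$ as an ordered sum of $\delta$ integers in $[1,c]$. This number is positive, so Proposition 3(b),(e) applies.

(ii) If $J\le(e-1)\delta$, put $a=0$ and argue as in (i) with $c=e-1$. Otherwise $J=e\delta-s$ with $1\le s<\delta$. Put $z_1=\dots=z_{e-2}=0$ and $z_{e-1}=z$. Terms of degree less than $\delta$ in $z+G(a)$ have weight at most $e(\delta-1)<J$. Hence $Q$ becomes
$$\binom\delta s\widehat F\bigl(G(a),\dots,G(a),z,\dots,z\bigr),$$
where $\widehat F$ is the symmetric multilinear form of $F^*$ and $z$ occurs $s$ times.

Now replace $z$ by $G(a)+\tau z$. The coefficient of $\tau$ is a nonzero multiple of $DF^*(G(a))z$. For $a\ne0$, the vector $G(a)$ is a nonzero zero of $F$, so $DF^*(G(a))\ne0$ by (N). The coefficient therefore has rank at least $M$, and Proposition 3(b) applies. ∎

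## 3. Free maps

Over $\mathbb R$ the variety $X$ may contain no line. Kollár [K] and Zhang [Z] obtain real rational curves by smoothing conjugate pairs of complex curves. In the same spirit, we deform a quadric cone with one real point into a sphere.

We use the following theorem of Dol'nikov and Karasev [DK, Theorem 1]. *Given $\mu$ and an even degree $j$, every real form of degree $j$ in sufficiently many variables is proportional to $|y|^j$ on some $\mu$-dimensional subspace.* Here $|y|^2=\sum y_l^2$.

For $\mu\ge2$, applying this to the square of a form of odd degree gives a subspace on which that form vanishes. Applying it repeatedly, to real and imaginary parts, gives the following consequence. There is a $\mu'$, depending only on $\mu$, $\ell$ and the degrees, such that any $\ell$ real or complex forms of positive degree in $\mu'$ variables are divisible by $|y|^2$ on a common real subspace of dimension $\mu$.

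**Proposition 5.** *Let $b\ge1$, and let $n$ be sufficiently large in terms of $b,d_1,\dots,d_r$. For every archimedean place $v$ and every nonzero zero $x\in k_v^n$ of $F$, there is a free map $g(t_0,\dots,t_b)$ over $k_v$ with $g(1,0,\dots,0)=x$.*

*Proof.* Put $\mu=\binom{b+2}2-1$. With $u=(u_1,\dots,u_d)$, write
$$\Psi(w,u)=w^dx+\sum_{j=1}^dw^{d-j}\Gamma_j(u_j),\qquad Q_i(w,u)=F_i(\Psi)=\sum_{j=1}^{dd_i}w^{dd_i-j}Q_{ij}(u).$$
By Proposition 4(i), applied to $F$, the list $(Q_{ij})$ has rank at least $(n-r)/(d+1)$. Choose $\mu'$ as above for this list.

Let $\xi$ be a matrix with $\mu'$ columns and $\eta$ a vector. Consider the coefficients of the monomials in $y$ in all the $DQ_{ij}(\xi y)\eta$. Their number $\ell'$ is independent of $n$. They are among the coefficients of the $Q_{ij}(\xi y+\eta y_0)$, so by Proposition 3(c),(d) their singular locus has codimension greater than $\ell'$ for large $n$. Their common zero set therefore has codimension $\ell'$.

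These coefficients are linear in $\eta$. If they were linearly dependent for every $\xi$, the zero set would have smaller codimension. So there is a $\xi$ over $k_v$ for which
$$\eta\mapsto\bigl(DQ_{ij}(\xi y)\eta\bigr)_{i,j}\in\bigoplus_{i,j}S_{j-1}$$
is onto. This property survives restriction of $y$ to a subspace.

By the choice of $\mu'$, we obtain a matrix $\xi_0$ with $\mu$ columns such that
$$Q_i(w,\xi_0y)=|y|^2W_i(w,y)$$
for some forms $W_i$, and such that
$$\eta\mapsto\bigl(D_uQ_i(w,\xi y)\eta\bigr)_i\in\bigoplus_iS_{dd_i-1}[w,y]\tag{3}$$
is onto for $\xi=\xi_0$. It is then onto for all $\xi$ near $\xi_0$.

Consider $\xi\mapsto(Q_i(w,\xi y))_i$ as a map into the space of tuples of forms of degrees $dd_i$ that vanish for $y=0$. Varying the $l$-th column of $\xi$ contributes $y_l$ times (3) to the derivative. Hence the map is a submersion at $\xi_0$. For small real $\varepsilon>0$, there is therefore a $\xi$ near $\xi_0$ with
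$$Q_i(w,\xi y)=q(w,y)W_i(w,y),\qquad q=|y|^2-\varepsilon wy_1 .$$

The form $q$ has signature $(\mu,1)$ and vanishes at $(w,y)=(1,0)$. The form $\operatorname{tr}(Z^2)-(\operatorname{tr}Z)^2$ on real symmetric matrices of size $b+1$ has the same signature, and it vanishes on all matrices $Z=tt^{\mathsf T}$. By Witt's theorem, there is an isometry from this form to $q$ that sends the matrix belonging to $t=(1,0,\dots,0)$ to $(1,0)$.

Evaluating the isometry at $tt^{\mathsf T}$ gives a basis $w(t),y_1(t),\dots,y_\mu(t)$ of the quadratic forms in $t$, with $q(w(t),y(t))=0$. Put
$$g(t)=\Psi\bigl(w(t),\xi y(t)\bigr).$$
Then $g$ has degree $e$, satisfies $F(g)=0$, and takes the value $x$ at $(1,0,\dots,0)$.

Every form of degree $ed_i-2$ in $t$ is a form of degree $dd_i-1$ in $w(t),y(t)$. By the chain rule, (3) becomes $DF(g)h$ with $h=(D_u\Psi)\eta\in S_{e-2}^n$. Hence $g$ is free. ∎

## 4. The auxiliary system

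We need two results on forms in many variables. Consider a list $\Phi$ of $\ell$ forms of degrees at most $\delta$ in $s$ variables, not all linear.

The first is Brauer's theorem [Br], combined with Birch's uniform bound for diagonal forms [B2]. *There is $s_0(\ell,\delta)$ such that, over any $p$-adic field, $\Phi$ has a nontrivial zero if $s\ge s_0$.*

The second follows from the asymptotic formula of Frei and Madritsch [FM], with the usual positivity criteria for its singular series and singular integral. *There is $C(\ell,\delta)$ with the following property. Let $\Phi$ be defined over $\mathcal O$, with singular locus of codimension at least $C$, and let $\omega\in\mathcal O^\ell$. Suppose that $\Phi=\omega$ has a nonsingular solution over $\mathcal O_v$ for every finite $v$, and that $\Phi$ has a nonsingular zero $\xi_v$ over $k_v$ for every archimedean $v$. Then $\Phi=\omega$ has solutions $\xi\in\mathcal O^s$. They can be chosen so that $\xi/L$ is arbitrarily close to $(\xi_v)_{v\mid\infty}$ for some positive integer $L$.*

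The numerical hypothesis in [FM] concerns the loci where the forms of one degree have dependent gradients. These lie in our singular locus, and the hypothesis does not involve $k$.

Enlarge $C$ so that $C\ge\max(s_0,\ell+2)$, and call $\Phi$ *admissible* if its singular locus has codimension at least $C$. For an admissible list we have two consequences.

**(L)** *If $v$ is finite or complex and $\Phi$ is defined over $k_v$, then $\Phi=\omega$ has a nonsingular solution over $k_v$ for every $\omega\in k_v^\ell$.*

Indeed, a general subspace of dimension $C$ meets the singular locus only at the origin, and it contains a nontrivial zero. Near that zero, $\Phi$ takes all small values at nonsingular points. By homogeneity it takes all values.

**(W)** *If $\Phi$ is defined over $k$, any family of nonsingular zeros at the archimedean places can be approximated by a zero in $k^s$.*

This follows from (L) and the case $\omega=0$ of [FM], after scaling.

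We now return to (2). For a point $x$ and a tuple $G$ of forms of degree $e$ on $\mathbb A^{M+m}$, take as unknowns the entries of matrices $U_1,\dots,U_{e-1},A,B$, and put
$$h(t)=x+\sum_{j=1}^{e-1}\Gamma_j(U_jt).$$

**Definition.** The *auxiliary list* $\Phi_x$ consists of the coefficients of the monomials of degrees $1,\dots,ed_i-1$ in $f_i(h(t)+G(At,0))$, for all $i$, together with the entries of $BA$. The vector $\omega$ consists of the corresponding coefficients of $P$ and entries of $I$.

The coefficient of a monomial of degree $j$ is a form of degree $j$ in the unknowns. The length $\ell$ and the degrees of $\Phi_x$ depend only on the $d_i$. If $f(x)=0$ and $G$ is free, then $\Phi_x=\omega$ is equivalent to (2).

Suppose that $G$ is free, $x$ is a nonsingular zero of $f$, and $n\ge M+r$. Then $\Phi_x$ has rank at least $M/(d+1)$. For a combination involving the first group of forms, put $B=0$ and apply Propositions 3(d) and 4(ii). Any other combination is $\operatorname{tr}(YBA)$ for a nonzero matrix $Y$. Its critical points satisfy $AY=0$, so its rank is at least $M$.

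We can now fix the constants, all of which depend only on $d_1,\dots,d_r$. First choose $M\ge m$ so large that these lists $\Phi_x$ are admissible, using Proposition 3(c). Then choose $N\ge\max(M+r,\,m^e)$ so large that, for $n\ge N$:

- Proposition 5 holds with $b=M+m$;
- $F$ is admissible, and so is the list of coefficients of $F(G)$ for $G$ with indeterminate coefficients on $\mathbb A^{M+m}$.

The last condition can be met by Proposition 3(c),(d),(e). **We assume $n\ge N$ from now on.**

For a positive integer $\Delta$, let $T_\Delta$ be the set of zeros $x\in\mathcal O^n$ of $f$ such that $\Delta$ belongs to the ideal generated by the $r\times r$ minors of $Df(x)$. Every nonsingular integral zero lies in some $T_\Delta$.

**Proposition 6.** *Let $G$ be a free map on $\mathbb A^{M+m}$ over $k$, and let $\Delta\ge1$. There is an integer $L\ge1$ with the following property. If $x\in T_\Delta$ and $\Phi_x$ has a nonsingular zero at every real place, then $x$ is a value of $\phi_G$ at a point with coordinates in $L^{-1}\mathcal O$.*

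*Proof.* For finite $v$, define $T_{\Delta,v}\subset\mathcal O_v^n$ in the same way as $T_\Delta$. This set is compact. For each of its points $x$, the system $\Phi_x=\omega$ has a nonsingular solution over $k_v$, by (L). The implicit function theorem gives nearby nonsingular solutions for nearby $x$. By compactness, the solutions can be chosen with denominators bounded in terms of $v$ alone.

We show that no denominator is needed for almost all $v$. Invert a multiple of $\Delta$ that makes $G$ integral, and let $\mathcal U$ be the scheme of nonsingular zeros of $f$ over the resulting ring. Consider the points of $\mathcal U$ at which the singular locus of $\Phi_x$ has codimension less than $\ell+2$. They form a constructible set that misses the generic fibre. This set therefore lies over finitely many places.

Let $v$ be any other prime of this ring, and let $x\in T_{\Delta,v}$. Then $x$ reduces to a point of $\mathcal U$. Over the residue field, consider the projective scheme $Z$ given by
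$$\Phi_{x,l}(\xi)=\omega_l\,\xi_0^{\deg\Phi_{x,l}},\qquad 1\le l\le\ell .$$
The Jacobian in $\xi$ has rank $\ell$ outside a set of codimension at least $\ell+2$ in the ambient space. The same is true within the hyperplane $\xi_0=0$. Hence $Z$ is a complete intersection of positive dimension, smooth in codimension one and not contained in that hyperplane. It is geometrically connected and normal, and so geometrically irreducible.

By the Lang–Weil estimate [LW], $Z$ has a rational point with $\xi_0\ne0$ and Jacobian in $\xi$ of rank $\ell$, once the residue field is large enough. The bound is independent of $x$, since the degrees and the number of variables are fixed. Hensel's lemma lifts this point to $\mathcal O_v$.

Thus there is an $L_0\ge1$ such that $\Phi_x=\omega$ has a nonsingular solution over $L_0^{-1}\mathcal O_v$ for all finite $v$ and all $x\in T_\Delta$. Apply [FM] to $\Phi_x(\xi/L_0)=\omega$, after clearing denominators. The archimedean conditions hold by hypothesis and by (L). We obtain a solution over $L_0^{-1}\mathcal O$. The resulting $A,B,h$ satisfy (2) and have coordinates in $L_0^{-e}\mathcal O$. Proposition 2 gives $\phi_G(A,B,h)=x$. ∎

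At a real place we write $|x|_v$ for the Euclidean length in $k_v^n$.

**Proposition 7.** *For each real place $v$, let $x_v\in k_v^n$ be a zero of $F$ of length 1. There are a free map $G$ on $\mathbb A^{M+m}$ over $k$, open neighbourhoods $V_v\subset k_v^n\setminus\{0\}$ of the $x_v$, and $\lambda_0\ge0$ such that $\Phi_x$ has a nonsingular zero over $k_v$ whenever $x\in\lambda V_v$ and $\lambda>\lambda_0$. If $f=F$, we can take $\lambda_0=0$.*

*Proof.* At each complex place choose any nonzero zero $x_v$ of $F$. For every archimedean $v$, Proposition 5 gives a free map
$$g=\sum_{j=0}^et_0^{e-j}g_j(t_1,\dots,t_{M+m}),\qquad g_0=x_v .$$
Its restriction $G_v=g_e$ to $t_0=0$ is free.

Let $v$ be real. We first find a nonsingular zero of the auxiliary list formed from $F,x_v,G_v$. Let $A$ be the inclusion of the first $m$ coordinates, and let $B=0$.

For $j<e$, every $n$-tuple $z$ of forms of degree $j$ in $t_1,\dots,t_m$ equals $\Gamma_j(U_jt)$ for a matrix $U_j$ depending affine-linearly on $z$. Indeed, since $n\ge m^e$, we can use one product for each monomial and place the coefficient in its first factor. Choose $U_j$ in this way for $z=g_j(At,0)$. Then $h(t)+G_v(At,0)=\bar g(1,t)$, where $\bar g$ is the restriction of $g$ to the coordinates $t_0,\dots,t_m$. So we have a zero of the list.

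Varying the $U_j$ changes $h$ by an arbitrary tuple of polynomials with terms of degrees $1,\dots,e-1$. After homogenization, these variations make up
$$\sum_{l=1}^mt_0t_l\,S_{e-2}^n .$$
Since $\bar g$ is free, $DF(\bar g)$ maps this space onto $\bigoplus_i\sum_lt_0t_lS_{ed_i-2}$. That is the space of all tuples with terms of degrees $1,\dots,ed_i-1$. Varying $B$ changes $BA$ arbitrarily and changes nothing else. The zero is therefore nonsingular.

By the implicit function theorem, a nonsingular real zero persists when $F,x_v,G_v$ are replaced by sufficiently close data $f^\lambda,x',G$, where
$$f_i^\lambda(x)=\lambda^{-d_i}f_i(\lambda x).$$
Note that $f^\lambda\to F$ as $\lambda\to\infty$, and that $f^\lambda=F$ for all $\lambda>0$ if $f=F$.

Each $G_v$, being free, is a nonsingular zero of the list of coefficients of $F(G)$. By (W), there is a $G$ over $k$ with $F(G)=0$ that is as close as required to all the $G_v$. We choose it close enough to be free as well.

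Finally, the substitution $U_j\mapsto\lambda^{1/j}U_j$, $A\mapsto\lambda^{1/e}A$ turns the list formed from $f,\lambda x',G$ into the list formed from $f^\lambda,x',G$, up to nonzero factors. This proves the proposition. ∎

## 5. Integer points

Propositions 6 and 7 cover the solutions lying near one real direction. Compactness of the set of directions allows us to cover them all.

**Theorem 1.** *Let $f$ satisfy (N), and let $n\ge N(d_1,\dots,d_r)$. The set of solutions of (1) in $\mathcal O^n$ is a finite union of polynomial families in each of the following cases:*

*(a) the $f_i$ are homogeneous and $k$ is any number field;*

*(b) all zeros of $f$ over $\bar k$ are nonsingular, and $k$ is $\mathbb Q$ or totally imaginary.*

*Proof.* Let $\psi$ be a polynomial map over $k$ with $f\circ\psi=0$. We first note that $\psi(L^{-1}\mathcal O^s)\cap\mathcal O^n$ is a finite union of polynomial families of solutions. After rescaling, we may assume $L=1$. Let $q$ be a common denominator of the coefficients of $\psi$. For $y_0\in\mathcal O^s$, the polynomial map $\psi(y_0+qz)-\psi(y_0)$ in $z$ has coefficients in $\mathcal O$. It suffices to keep the finitely many classes $y_0$ modulo $q$ for which $\psi(y_0)$ is integral.

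The set
$$\prod_{v\ \mathrm{real}}\{x\in k_v^n: F(x)=0,\ |x|_v=1\}$$
is compact. Cover it by finitely many products $\prod V_v$ from Proposition 7, and let $\phi_1,\phi_2,\dots$ be the corresponding maps $\phi_G$. If $f(x)=0$ and all the lengths $|x|_v$ are large, then all the $F(x/|x|_v)$ are small. Hence $(x/|x|_v)_v$ lies in one of these products. When $f=F$, this holds for every nonzero zero.

By Proposition 6, there is therefore a $\lambda_0$, equal to 0 when $f=F$, with the following property:

$(*)$ For each $\Delta$ there is an $L$ such that every $x\in T_\Delta$ with $|x|_v>\lambda_0$ at all real places is a value of some $\phi_j$ at a point with coordinates in $L^{-1}\mathcal O$.

In case (b), the Nullstellensatz gives a single $\Delta$ such that $T_\Delta$ contains all integral solutions. If $k$ is totally imaginary, $(*)$ covers them all. If $k=\mathbb Q$, it omits only finitely many, and each of these is a constant family.

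In case (a), choose an integral ideal in each ideal class, and a positive integer $\kappa$ lying in all the chosen ideals. Every nonzero integral solution is $\lambda x'$, where the coordinates of $x'$ generate a chosen ideal and $\lambda\in\kappa^{-1}\mathcal O$.

By (N) and the Nullstellensatz, there are positive integers $\Delta_0,\nu$ such that $\Delta_0$ times any monomial of degree $\nu$ lies in the ideal of $\mathcal O[x_1,\dots,x_n]$ generated by the $F_i$ and the $r\times r$ minors of $DF$. Thus $x'\in T_\Delta$ for $\Delta=\Delta_0\kappa^\nu$. Now use $(*)$, apply the first paragraph to the maps $(\lambda,y)\mapsto\lambda\phi_j(y)$, and add the zero solution. ∎

For example, for each $d$ and all $n\ge N(d)$, the integer solutions of
$$a_1x_1^d+\dots+a_nx_n^d=a$$
are a finite union of polynomial families, for any nonzero integers $a_i$ and any integer $a$.

**Remark.** Neither nonsingularity nor the restriction on $k$ in (b) can simply be dropped. If the cubic form $E$ defines an elliptic curve of positive rank over $\mathbb Q$, the integer zeros of $E(x_1,x_2,x_3)^2+x_4^6+\dots+x_n^6$ are not a finite union of polynomial families. Over $k=\mathbb Q(\sqrt[3]2)$, the equation $x_1^2+\dots+x_n^2=1$ has infinitely many integral solutions, by the unit theorem applied to $\mathcal O[i]$. All its polynomial solutions are constant, because $k$ has a real place.

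## 6. Rational points

For smooth projective rationally connected varieties over local fields, Kollár [K] proved that R-equivalence has finitely many classes, and that over $\mathbb R$ these are the connected components. Cubic hypersurfaces over $p$-adic fields were treated by Madore [M], and complete intersections over function fields of complex curves by Pirutka [Pi]. For intersections of two quadrics, see [CSS].

A stronger property is that finitely many morphisms from $k$-rational varieties cover $X(k)$. Colliot-Thélène and Sansuc studied it for rational surfaces [CTS, §2.8], and it can fail for such surfaces over $\mathbb Q(s,t)$ [STZ]. We prove both properties for $X$.

When $k$ is totally imaginary, part (ii) below is not new: Peck's theorem on common zeros of forms [Pe] joins any two rational points by two lines. That argument fails when $k$ has a real place, and it gives no parametrization.

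**Theorem 2.** *Let $X\subset\mathbb P^{n-1}$ be a smooth complete intersection of degrees $d_1,\dots,d_r\ge2$ over a number field $k$, with $n\ge N(d_1,\dots,d_r)$.*

*(i) There are finitely many $k$-morphisms $Y_j\to X$, with each $Y_j$ open in an affine space, such that $X(k)$ is the union of the images of the $Y_j(k)$. One morphism suffices if $k$ is totally imaginary.*

*(ii) The natural map*
$$X(k)/\mathrm R\longrightarrow\prod_{v\ \mathrm{real}}\pi_0\bigl(X(k_v)\bigr)$$
*is a bijection. In particular, $X(k)/\mathrm R$ is finite.*

*Proof.* Take $f=F$ and put $X_\infty=\prod_{v\ \mathrm{real}}X(k_v)$. This is a compact manifold, and it is a point if $k$ is totally imaginary. By (W), the image of $X(k)$ is dense in it.

For $p\in X_\infty$, choose representatives $x_v$ of length 1, and take $G$ and $V_v$ from Proposition 7. Let $\Omega_p$ be the open neighbourhood of $p$ consisting of the points that have a representative in $V_v$ at each real $v$.

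Consider a rational point whose image lies in $\Omega_p$. Multiply an integral representative by an element of $\mathcal O$ with suitable signs at the real places. This gives a representative $x\in\mathcal O^n$ lying in a positive multiple of $V_v$ for every real $v$. It belongs to some $T_\Delta$. By Propositions 6 and 7, it is a value of $\phi_G$ at a $k$-point.

The map $\phi_G$ defines a morphism from the open set $\{\phi_G\neq0\}$ to $X$. Finitely many $\Omega_p$ cover $X_\infty$, which proves (i).

Given two rational points in $\Omega_p$, restrict $\phi_G$ to a line through preimages of both. The resulting rational map extends to a morphism $\mathbb P^1\to X$. So all rational points in $\Omega_p$ lie in one R-equivalence class $\theta(p)$.

If $p'\in\Omega_p$, then $\Omega_p\cap\Omega_{p'}$ contains a rational point, and hence $\theta(p')=\theta(p)$. Thus $\theta$ is locally constant on $X_\infty$. It sends the image of a rational point to the class of that point. Rational points in the same component of $X_\infty$ are therefore R-equivalent.

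Conversely, R-equivalent points lie in the same component because $\mathbb P^1(\mathbb R)$ is connected. Every component contains a rational point by density. This proves (ii). ∎

**Remark.** The bound $N$ is computable but not explicit. No explicit bound is given in [DK], although for each degree and each $\mu$ the least sufficient number of variables can be found by Tarski's algorithm. We do not know whether Theorem 1 holds in the range of Birch's theorem, or whether a single parametrization covers each R-equivalence class when $k$ has a real place.
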